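\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[A Liouville theorem for Hermitian targets]{A Liouville theorem for Hermitian metrics of negative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we consider holomorphic maps defined on a complete K\"ahler manifold of nonnegative Ricci curvature. We show in Theorem \ref{main} that such a map is constant if the target is a projective manifold carrying a Hermitian metric of negative holomorphic sectional curvature. This removes the K\"ahler condition on the target metric from the Liouville theorem of Yau and Royden, in every dimension and with no further assumption on the source. Along the way we prove in Theorem \ref{RC} that a map of logarithmic growth into projective space always dominates a rationally connected variety.
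\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

Negative curvature of the target limits the size of a holomorphic map. For maps from the unit disc this is the lemma of Ahlfors \cite{Ahlfors}, and it holds for every Hermitian target whose holomorphic sectional curvature has a negative upper bound. For a complete K\"ahler source with Ricci curvature bounded below, Yau \cite{Yau} obtained the corresponding estimate under the stronger assumption that the bisectional curvature of the target has a negative upper bound. Royden \cite{Royden} then showed that holomorphic sectional curvature suffices, provided that the target metric is K\"ahler. In both cases, a map from a source of nonnegative Ricci curvature has to be constant.

Royden's argument uses the symmetries of the K\"ahler curvature tensor, which the Chern curvature of a Hermitian metric does not have. In this article, we ask how much of his conclusion survives without them.

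Let $(X^n,g)$ be a K\"ahler manifold and $(Y,h)$ a Hermitian manifold. All manifolds are connected. We write $R^h$ for the curvature of the Chern connection of $h$, and
$$H^h(v)=R^h_{v\bar vv\bar v}/|v|^4$$
for its {\em holomorphic sectional curvature}, where $v\neq 0$ is a vector of type $(1,0)$. Our main result is the following:

\begin{theorem}\label{main}
Let $(X^n,g)$ be a complete K\"ahler manifold with $\Ric\geq 0$. Let $Y$ be a projective manifold which admits a Hermitian metric $h$ with $H^h<0$. Then every holomorphic map $f:X\to Y$ is constant.
\end{theorem}

Nothing is assumed here about the torsion of $h$, nor about the sectional curvature, the volume growth or the function theory of $X$.

To put the theorem in context, let us recall Royden's estimate. If $g$ is complete with $\Ric\geq -kg$, where $k\geq 0$, and $h$ is K\"ahler with $H^h\leq-\kappa<0$, then a holomorphic map $f$ of maximal rank $\nu\geq 1$ satisfies
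\begin{equation}\label{eq:Royden}
|df|^2:=\tr_g f^*h\ \leq\ \frac{2\nu}{\nu+1}\,\frac{k}{\kappa}.
\end{equation}
This leads to a familiar question (cf. \cite{YZ,BS}):

\begin{question}\label{question}
Does an estimate like \eqref{eq:Royden} hold when $h$ is only Hermitian? In particular, is $f$ constant when $k=0$?
\end{question}

The positive answers known to us all ask for more from $h$. Yang and Zheng \cite{YZ} replaced $H^h$ by their {\em real bisectional curvature}, whose negativity is a stronger condition. Broder and Stanfield \cite{BS} improved on this by separating the symmetric and skew-symmetric parts of $\nabla df$. Their curvature condition involves the torsion, and it is controlled by $H^h$ when $h$ is pluriclosed.

Theorem \ref{main} answers the second half of Question \ref{question} for projective targets. Projectivity can be relaxed as follows.

\begin{corollary}\label{corKahler}
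The conclusion of Theorem \ref{main} holds for every compact complex manifold $Y$ which admits a K\"ahler metric and also a Hermitian metric $h$ with $H^h<0$.
\end{corollary}

The reason is that such a $Y$ is projective. This fact belongs to the canonical ampleness problem, studied for K\"ahler metrics in \cite{WY,TY,DT} and for the Chern holomorphic sectional curvature by Qin and Tian \cite{QT}. We claim no novelty for it, and include a short deduction for completeness.

\begin{remark}
We do not answer Question \ref{question} in full. We prove neither a pointwise bound for $k>0$ nor the Liouville property for arbitrary noncompact or non-K\"ahlerian targets.
\end{remark}

What we can prove for all $k$ and all Hermitian targets is an integral form of \eqref{eq:Royden}, with the same constant.

\begin{proposition}\label{mean}
Let $(X^n,g)$ be a K\"ahler manifold with $\Ric\geq-kg$, where $k\geq0$, and let $(Y,h)$ be a Hermitian manifold with $H^h\leq-\kappa<0$. If $f:X\to Y$ is holomorphic of maximal rank $\nu\geq1$, then for every real Lipschitz function $\zeta$ with compact support in $X$,
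\begin{equation}\label{eq:mean}
\big\|\,\zeta^2|df|^2\big\|_{L^2}\ \leq\ \frac{2\nu}{(\nu+1)\kappa}\,\big\|\,k\zeta^2+4|\partial\zeta|^2\big\|_{L^2}.
\end{equation}
\end{proposition}

When $g$ is complete and $k=0$, this says that the average of $|df|^2$ over a ball of radius $R$ is $O(R^{-2})$. Such decay does not by itself make $f$ constant. The inclusion $\C^n\subset\CP^n$ has it, and so does the projection $T^*\CP^1\to\CP^1$ for the Eguchi--Hanson metric. Our second step is to show that all maps with this behavior resemble these two examples.

Let $p_t$ be the heat kernel of $X$ and fix a point $o\in X$. For a function $\phi$ on $X$ we write $E_t\phi=\int_Xp_t(o,y)\phi(y)\,dV(y)$.

\begin{definition}
A measurable function $e\geq0$ on $X$ is of {\em logarithmic type} if there is a constant $C$ such that
$$\int_1^tE_se\,ds\leq C\log t,\qquad\forall\ t\geq2.$$
A holomorphic map $f:X\to\CP^N$ has {\em logarithmic growth} if its energy density with respect to the Fubini--Study metric is of logarithmic type.
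\end{definition}

For the energy density, the integral above is a Nevanlinna characteristic of $f$. Defining it by the heat diffusion goes back to the probabilistic approach to value distribution theory; see Atsuji \cite{Atsuji}. Our second main result describes the images of these maps:

\begin{theorem}\label{RC}
Let $(X^n,g)$ be a complete K\"ahler manifold with $\Ric\geq0$, and let $f:X\to\CP^N$ be a nonconstant holomorphic map of logarithmic growth. Denote by $r$ the maximal rank of $df$ and by $Z$ the Zariski closure of $f(X)$. Then
\begin{enumerate}
\item $\dim Z=r$;
\item every smooth projective model of $Z$ is rationally connected.
\end{enumerate}
\end{theorem}

The proof of (1) counts jets of sections along the image, as in the algebraicity criteria of Bost \cite{Bost}. Its tools are the associated maps and Pl\"ucker inequalities of Ahlfors and Weyl \cite{Ahlfors2}, and generalized Wronskians as in Vitter \cite{Vitter} and Fujimoto \cite{Fujimoto}. The point is to estimate derivatives of arbitrarily high order when only the Ricci curvature of $X$ is under control. We do this by bounding each Wronskian by the energy densities of the preceding associated maps. Part (2) then follows from a criterion of Campana, Demailly and Peternell \cite{CDP}.

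We close the introduction with a consequence of Theorem \ref{RC} for the function theory of $X$.

\begin{corollary}\label{corpoly}
Let $(X^n,g)$ be a complete K\"ahler manifold with $\Ric\geq0$, and let $f_1,\ldots,f_N$ be holomorphic functions of polynomial growth on $X$, not all constant. Then $\C(f_1,\ldots,f_N)$ is the function field of a rationally connected projective manifold.
\end{corollary}

\section{A divergence formula and proof of Proposition \ref{mean}}

We begin with our conventions. On the K\"ahler manifold $(X^n,g)$ we put
$$\Delta=g^{i\bar j}\partial_i\partial_{\bar j},\qquad \Ric_{i\bar j}=-\partial_i\partial_{\bar j}\log\det g,$$
and the Fubini--Study form is $\omega_{FS}=\sqrt{-1}\,\partial\overline\partial\log|z|^2$. Hermitian products are linear in the first variable. Holomorphic Hermitian bundles carry their Chern connections, so a holomorphic section $s$ satisfies
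\begin{equation}\label{eq:comm}
\nabla_{\bar j}\nabla_is=-R_{i\bar j}s.
\end{equation}

Let $f:X\to(Y,h)$ be holomorphic. Then $df$ is a holomorphic section of $T^*X\otimes f^*TY$, where $T$ stands for the holomorphic tangent bundle. Under a local unitary frame of $X$, denote by $f_j$ and $f_{j,i}$ the components of $df$ and of its covariant derivative of type $(1,0)$. Set
$$\alpha_{i\bar j}=\langle f_i,f_j\rangle,\qquad u=\sum_i\alpha_{i\bar i}=|df|^2,\qquad S_{ij}=\tfrac12(f_{i,j}+f_{j,i}).$$
The skew-symmetric part of $f_{j,i}$ is given by the torsion of $h$, and it enters the usual formula for $\Delta u$. We shall use instead the $(1,0)$-form $\vartheta$ with components
$$\vartheta_j=2\sum_i\langle S_{ij},f_i\rangle,$$
which coincides with $2\partial u$ when $h$ is K\"ahler.

\begin{lemma}\label{div}
Suppose that $\Ric\geq-kg$ and $H^h\leq-\kappa$. Then $\sum_j\vartheta_{j,\bar j}$ is real, and
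\begin{equation}\label{eq:div}
\sum_j\vartheta_{j,\bar j}\ \geq\ 2|S|^2+\kappa\,(u^2+|\alpha|^2)-2ku.
\end{equation}
\end{lemma}

\begin{proof}
Let $R^g$ be the curvature of $g$. By \eqref{eq:comm},
$$\langle\nabla_{\bar j}f_{p,i},f_q\rangle=\sum_lR^g_{i\bar jp\bar l}\,\alpha_{l\bar q}-R^h(f_i,\bar f_j,f_p,\bar f_q).$$
We differentiate $\vartheta_j=\sum_i\langle f_{i,j}+f_{j,i},f_i\rangle$, and use the K\"ahler symmetries of $R^g$ together with $\sum_{i,j}\langle S_{ij},f_{i,j}\rangle=|S|^2$. This gives
\begin{equation}\label{eq:div2}
\sum_j\vartheta_{j,\bar j}=2|S|^2+2\sum_{i,l}\Ric_{i\bar l}\alpha_{l\bar i}-\sum_{i,j}\big\{R^h(f_j,\bar f_j,f_i,\bar f_i)+R^h(f_i,\bar f_j,f_j,\bar f_i)\big\}.
\end{equation}
The Ricci term is at least $-2ku$. For the last sum we average over directions, as Royden did. The mean of $v_i\bar v_jv_p\bar v_q$ over the unit sphere of $\C^n$ is $(\delta_{ij}\delta_{pq}+\delta_{iq}\delta_{pj})/n(n+1)$. Hence that sum is $n(n+1)$ times the mean of $R^h_{w\bar ww\bar w}$, where $w=df(v)$. No symmetry of $R^h$ is needed for this, because both contractions are present in \eqref{eq:div2}. In the same way, $n(n+1)$ times the mean of $|w|^4$ is $u^2+|\alpha|^2$. The lemma follows.
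\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{mean}.}]
The Cauchy--Schwarz inequality gives $|\vartheta|\leq2|S|\sqrt u$. Since $g$ is K\"ahler, for a real Lipschitz function $\chi$ with compact support we have
$$\int_X\chi^2\sum_j\vartheta_{j,\bar j}\leq2\int_X|\chi|\,|\partial\chi|\,|\vartheta|\leq2\int_X\chi^2|S|^2+2\int_X|\partial\chi|^2u.$$
Combine this with \eqref{eq:div} and with $|\alpha|^2\geq u^2/\nu$, and take $\chi=\zeta^2$. We obtain
$$\frac{(\nu+1)\kappa}{\nu}\int_X\zeta^4u^2\leq2\int_X\zeta^2u\,\big(k\zeta^2+4|\partial\zeta|^2\big).$$
One more application of the Cauchy--Schwarz inequality yields \eqref{eq:mean}.
\end{proof}

\section{Holomorphic tensors and the heat kernel}

Throughout this section and the next, $(X^n,g)$ is complete with $\Ric\geq0$. Let $B_R$ be the ball of radius $R$ about $o$, and let $V_x(R)$ be the volume of the ball of radius $R$ about $x$. The letter $C$ denotes positive constants which may change from line to line.

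Let us list the standard facts that we need. By the Bishop--Gromov theorem, $V_x(R)/R^{2n}$ is nonincreasing. The kernel $p_t$ of the equation $\partial_t=\Delta$ has total mass one, and by Li and Yau \cite{LY}, with $\rho=\operatorname{dist}(x,y)$,
\begin{gather}
\frac{e^{-C\rho^2/t}}{CV_x(\sqrt t)}\leq p_t(x,y)\leq\frac{Ce^{-\rho^2/(Ct)}}{V_x(\sqrt t)},\label{eq:gauss}\\
p_s(x,y)\leq(t/s)^n\,p_t(x,y),\qquad 0<s\leq t.\label{eq:harnack}
\end{gather}
The upper bound in \eqref{eq:gauss} also holds for $\sqrt t\,|\nabla_yp_t(x,y)|$; see \cite{Kotschwar}. Finally, by \cite[Chapter I, Theorem 4.2]{SY}, for $R\geq1$ there are smooth functions $0\leq\chi_R\leq1$ with
\begin{equation}\label{eq:cutoff}
\chi_R=1\ \text{on}\ B_R,\qquad\operatorname{supp}\chi_R\subset B_{CR},\qquad|\nabla\chi_R|+|\Delta\chi_R|\leq C.
\end{equation}

We write $P_t$ for the heat semigroup, so that $E_t\phi=P_t\phi(o)$. A nonnegative function or measure will be called {\em tempered} if its integral over $B_R$ is bounded by a polynomial in $R$. By \eqref{eq:gauss}, for any given $x$, a function $b\geq0$ is tempered if and only if $P_tb(x)$ is bounded by a polynomial in $t$ for $t\geq1$.

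If $e$ is of logarithmic type, then \eqref{eq:harnack} gives
\begin{equation}\label{eq:decay}
E_te\ \leq\ \frac{2^n}{t}\int_t^{2t}E_se\,ds\ \leq\ \frac{C\log(2t)}{t},\qquad\forall\ t\geq1.
\end{equation}
In particular, $e$ is tempered.

The first lemma is a form of Jensen's formula.

\begin{lemma}\label{jensen}
Let $w\not\equiv0$ be a holomorphic section of a Hermitian vector bundle on $X$, and put $\phi=\log|w|^2$. Let $a\geq0$ be measurable and let $b\geq0$ be smooth. Assume that $b$ and $\phi^+$ are tempered, and that $\Delta\phi\geq a-b$ outside a proper analytic subset which contains the zeros of $w$. Then $E_t\phi$ is finite for all $t>0$, and
\begin{equation}\label{eq:jensen}
\int_1^tE_sa\,ds\ \leq\ E_t\phi-E_1\phi+\int_1^tE_sb\,ds,\qquad\forall\ t\geq1.
\end{equation}
\end{lemma}

\begin{proof}
Locally, $\phi$ differs from a plurisubharmonic function by a smooth one. So $\phi$ is locally integrable, and $\Delta\phi$ is a measure whose restriction to any set of volume zero is nonnegative. Hence $\Delta\phi+b\geq a$ as measures on $X$.

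Consider first any locally integrable function $\psi$ such that $|\psi|$ is tempered and $\mu=\Delta\psi+b$ is a nonnegative measure. Testing against $\chi_R$ shows that $\mu$ is tempered. Fix $x$ and write $p_\tau=p_\tau(x,\cdot)$. Then
$$\frac{d}{d\tau}\int_X\chi_Rp_\tau\psi=\int_X\chi_Rp_\tau\,(d\mu-b\,dV)-\int_X\psi\,\big\{\Delta(\chi_Rp_\tau)-\chi_R\Delta p_\tau\big\}.$$
The expression in braces vanishes on $B_R$ and is bounded by $C(p_\tau+|\nabla p_\tau|)$. So the last integral tends to zero as $R\to\infty$, uniformly for $\tau$ in compact subsets of $(0,\infty)$. It follows that
\begin{equation}\label{eq:green}
P_t\psi(x)-P_s\psi(x)=\int_s^t\big(P_\tau\mu(x)-P_\tau b(x)\big)\,d\tau,\qquad0<s<t.
\end{equation}

It thus suffices to prove that $\phi^-$ is tempered, for then \eqref{eq:green} with $\psi=\phi$ implies \eqref{eq:jensen}. Choose $x$ with $w(x)\neq0$, and let $\psi=\max\{\phi,-M\}$ with $M>0$. This function is continuous, $|\psi|$ is tempered, and $\Delta\psi\geq-b$, since both $\phi$ and the constant $-M$ satisfy this inequality. Letting $s\to0$ in \eqref{eq:green}, we get
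$$P_t\big(\min\{\phi^-,M\}\big)(x)\leq P_t\phi^+(x)-\phi(x)+\int_0^tP_\tau b(x)\,d\tau.$$
The integral converges at $\tau=0$ because $b$ is continuous and tempered. The right hand side is independent of $M$ and is bounded by a polynomial in $t\geq1$. Letting $M\to\infty$, we conclude that $\phi^-$ is tempered.
\end{proof}

Now let $f:X\to\CP^N$ be a holomorphic map of logarithmic growth. Put $L=f^*\mathcal O(1)$, with the metric pulled back from $\CP^N$, and let $u=\tr_gf^*\omega_{FS}$. Fix $\lambda>0$ such that
\begin{equation}\label{eq:lambda}
\int_1^tE_su\,ds\leq\lambda\log t,\qquad\forall\ t\geq2.
\end{equation}
For integers $m,\ell\geq0$ and a Hermitian vector space $W$, consider the bundle
$$W\otimes(T^*X)^{\otimes m}\otimes L^\ell.$$
Since $g$ is K\"ahler, the trace of the curvature of $T^*X$ is $-\Ric\leq0$, while that of $L$ is $u$. So by \eqref{eq:comm} and the Cauchy--Schwarz inequality, a local holomorphic section $w$ of this bundle satisfies
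\begin{equation}\label{eq:bochner}
\Delta\log|w|^2\geq-\ell u\qquad\text{where}\ w\neq0.
\end{equation}
The next lemma will be applied repeatedly. It bounds the degree of a holomorphic tensor, and it also produces new functions of logarithmic type.

\begin{lemma}\label{key}
Let $w\not\equiv0$ be a holomorphic section of $W\otimes(T^*X)^{\otimes m}\otimes L^\ell$ on $X$. Suppose that $|w|^2\leq Ce^m$ almost everywhere for some function $e$ of logarithmic type $($for $m=0$ this means that $w$ is bounded$)$. Then
\begin{enumerate}
\item $m\leq\lambda\ell$;
\item if $a\geq0$ is measurable and $\Delta\log|w|^2\geq a-\ell u$ outside a proper analytic subset, then $a$ is of logarithmic type.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be as in (2); by \eqref{eq:bochner}, the choice $a=0$ is always allowed. The functions $u$ and $e$ are tempered, so Lemma \ref{jensen} applies to $\phi=\log|w|^2$ and $b=\ell u$. By the concavity of the logarithm and \eqref{eq:decay},
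$$E_t\phi\leq C+m\log E_te\leq C-m\log t+m\log\log(2t),\qquad\forall\ t\geq2.$$
Together with \eqref{eq:jensen} and \eqref{eq:lambda}, this gives
$$m\log t+\int_1^tE_sa\,ds\leq\lambda\ell\log t+m\log\log(2t)+C,\qquad\forall\ t\geq2.$$
Statement (2) is now clear, and (1) follows by letting $t\to\infty$.
\end{proof}

\section{Maps of logarithmic growth and proof of Theorem \ref{RC}}

We keep the notation of the previous section, and assume that $f$ has maximal rank $r\geq1$. Fix $d\geq1$. Let $V\subset H^0(X,L^d)$ be the space of pullbacks of homogeneous polynomials of degree $d$, equipped with any Hermitian product. Note that
\begin{equation}\label{eq:eval}
|s(x)|\leq C\|s\|,\qquad\forall\ s\in V,\ x\in X.
\end{equation}

Given local holomorphic coordinates and a local holomorphic frame of $L$, denote by $D^is$ the tensor formed by the partial derivatives of $s$ of order $i$. The subspaces
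$$F_i(x)=\{s\in V\mid D^ls(x)=0\ \text{for all}\ l<i\},\qquad F_0(x)=V,$$
do not depend on these choices. Let $m_j$ be the maximum over $X$ of the codimension of $F_{j+1}(x)$, and put
$$m_{-1}=0,\qquad n_i=m_i-m_{i-1},\qquad\beta_j=\sum_{i\leq j}i\,n_i.$$
By the identity theorem, $m_j=\dim V$ for large $j$. Outside a proper analytic subset all these maxima are attained. On the remaining open set $X^0$, the $F_i$ are holomorphic subbundles of the trivial bundle $V$, and $D^i$ defines a bundle map
$$\sigma_i:F_i\to(T^*X)^{\otimes i}\otimes L^d$$
with kernel $F_{i+1}$.

Denote by $\mathrm{II}_j:F_{j+1}\to T^*X\otimes(V/F_{j+1})$ the second fundamental form of $F_{j+1}$, and by $e_j$ the square of its Hilbert--Schmidt norm. This is the energy density of the associated map $x\mapsto F_{j+1}(x)$ into the Grassmannian. By the usual formula for the curvature of a subbundle,
\begin{equation}\label{eq:plucker}
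e_j=\Delta\log|\delta|^2
\end{equation}
for any local holomorphic frame $\delta$ of the line bundle $\Lambda^{m_j}(V/F_{j+1})^*\subset\Lambda^{m_j}V^*$.

We need two lemmas, both of a local nature.

\begin{lemma}\label{symbol}
On $X^0$, the operator norm of $\sigma_i$ satisfies $\|\sigma_i\|^2\leq Ce_0e_1\cdots e_{i-1}$.
\end{lemma}

\begin{proof}
For $i=0$ this is \eqref{eq:eval}. Let $x\mapsto s_x$ be a local holomorphic section of $F_{i+1}$, so that $(D^ls_x)(x)=0$ for all $l\leq i$. Differentiate these equations in $x$ along a vector $v$ of type $(1,0)$, and write $\partial_vs\in V$ for the derivative of the $V$-valued function $s_x$. The equations with $l<i$ show that $\partial_vs\in F_i$, and the one with $l=i$ gives
$$\sigma_{i+1}(s)(v,\cdot\,,\ldots,\cdot)=-\sigma_i(\partial_vs).$$
The right hand side depends only on the class of $\partial_vs$ modulo $F_{i+1}$, which is $\mathrm{II}_i(s)(v)$. Summing the squared norms over a unitary frame, we get $\|\sigma_{i+1}\|^2\leq\|\sigma_i\|^2e_i$. The lemma follows by induction.
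\end{proof}

\begin{lemma}\label{wronski}
For each $j\geq0$ there is a holomorphic section $w_j\not\equiv0$ of
$$\Lambda^{m_j}V^*\otimes(T^*X)^{\otimes\beta_j}\otimes L^{dm_j},$$
defined on all of $X$, such that on $X^0$
\begin{gather}
\Delta\log|w_j|^2\geq e_j-dm_ju,\label{eq:w1}\\
|w_j|^2\leq C(e_0+\cdots+e_{j-1})^{\beta_j}.\label{eq:w2}
\end{gather}
For $j=0$, the inequality \eqref{eq:w2} means that $w_0$ is bounded.
\end{lemma}

\begin{proof}
Write $m=m_j$, and let $i_1\leq\cdots\leq i_m$ be the sequence in which each integer $0\leq i\leq j$ occurs $n_i$ times. In a chart of $X$ with a frame of $L$, define
$$w_j(s_1,\ldots,s_m)=\sum_{\pi\in\mathfrak S_m}\operatorname{sgn}(\pi)\,D^{i_1}s_{\pi(1)}\otimes\cdots\otimes D^{i_m}s_{\pi(m)}.$$
This is holomorphic on the whole chart. Each of its components is a determinant whose $l$-th row is a partial derivative of order $i_l$, evaluated on $s_1,\ldots,s_m$.

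Let us check that $w_j$ is globally defined. Under a change of chart and frame, $D^i$ transforms as a tensor up to derivatives of order less than $i$. Expand the determinants accordingly, and consider a term in which at least one row has been replaced by a row of lower order. Let $i$ be the smallest original order of such a row. The term then contains at least $m_{i-1}+1$ rows of order less than $i$. At every point of $X$, the derivatives of order less than $i$ span a subspace of $V^*$ of dimension at most $m_{i-1}$. Hence this term is zero, and $w_j$ transforms as a section of the stated bundle.

At $x\in X^0$, the form $w_j$ vanishes as soon as one of its arguments lies in $F_{j+1}(x)$. So locally $w_j=\delta\otimes\tau$, where $\delta$ is as in \eqref{eq:plucker} and $\tau$ is a holomorphic section of $(T^*X)^{\otimes\beta_j}\otimes L^{dm}$. Choose a unitary basis $s_1,\ldots,s_m$ of $F_{j+1}(x)^\perp$ with $s_l\in F_{i_l}(x)$. Since $D^is_l(x)=0$ for $i<i_l$, the determinants are block triangular at $x$. Therefore $w_j(s_1,\ldots,s_m)$ is the tensor product, over $0\leq i\leq j$, of the exterior products of the $n_i$ vectors $\sigma_i(s_l)$ with $i_l=i$. These vectors are linearly independent, so $w_j(x)\neq0$. Moreover,
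$$|w_j|^2\leq C\prod_{i\leq j}\|\sigma_i\|^{2n_i}.$$
Now \eqref{eq:w2} follows from Lemma \ref{symbol}, and \eqref{eq:w1} follows from \eqref{eq:plucker} and from \eqref{eq:bochner} applied to $\tau$.
\end{proof}

For the second part of the theorem we will use the following result \cite[Criterion 1.1]{CDP}.

\begin{theorem}[Campana--Demailly--Peternell]\label{CDP}
Let $M$ be a projective manifold and $A$ an ample line bundle on $M$. Then $M$ is rationally connected if and only if there is a constant $C_A>0$ such that
$$H^0\big(M,(T^*M)^{\otimes m}\otimes A^\ell\big)=0$$
for all positive integers $m,\ell$ with $m\geq C_A\ell$.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{RC}.}]
Firstly, we claim that every $e_j$ is of logarithmic type, and that
\begin{equation}\label{eq:beta}
\beta_j\leq\lambda\,d\,m_j.
\end{equation}
We argue by induction on $j$. Suppose that $e_0,\ldots,e_{j-1}$ are of logarithmic type, which is an empty assumption for $j=0$. By \eqref{eq:w2}, Lemma \ref{key} applies to $w_j$. Its first part is \eqref{eq:beta}. By \eqref{eq:w1}, its second part shows that $e_j$ is of logarithmic type. This proves the claim. Note that the constant $\lambda$ does not depend on $d$ or $j$.

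Secondly, let us bound $N_d=\dim V$. Near a general point of $X$ there are coordinates in which $f$ depends only on $z_1,\ldots,z_r$. In a frame of $L$ pulled back from $\CP^N$, the same is true for all elements of $V$. Hence for every integer $J\geq1$,
$$m_{J-1}\leq\binom{J+r-1}{r}\leq J^r.$$
Let $J$ be the integer part of $(N_d/2)^{1/r}$, so that $m_{J-1}\leq N_d/2$, and take $j$ so large that $m_j=N_d$. Then
$$\beta_j\geq J\,(N_d-m_{J-1})\geq JN_d/2.$$
Comparing with \eqref{eq:beta}, we get $J\leq2\lambda d$, and therefore
$$N_d\leq2\,(2\lambda d+1)^r,\qquad\forall\ d\geq1.$$
The variety $Z$ is irreducible because $X$ is connected, and $N_d$ is its Hilbert function. So $\dim Z\leq r$. The opposite inequality is obvious, and part (1) is proved.

Finally, let $M\subset\CP^{N'}$ be a smooth projective model of $Z$. A birational map from $Z$ to $M$ is given by homogeneous polynomials $q_0,\ldots,q_{N'}$ of a common degree $d_0$, not all vanishing on $Z$. Their pullbacks form a bounded holomorphic section $q\not\equiv0$ of $\C^{N'+1}\otimes L^{d_0}$. It defines a meromorphic map $f'$ from $X$ to $M$, which is holomorphic on the complement $X'$ of an analytic set of codimension at least two. Since $f(X)$ is Zariski dense in $Z$ and $\dim Z=r$, the map $f'$ is a submersion at a general point.

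Put $u'=\tr_g(f')^*\omega_{FS}$. Outside the zeros of $q$ we have
$$\Delta\log|q|^2=u'-d_0u.$$
By Lemma \ref{key} with $m=0$, the function $u'$ is of logarithmic type.

Now let $\eta\neq0$ be a holomorphic section of $(T^*M)^{\otimes m}\otimes\mathcal O_M(\ell)$, where $m,\ell\geq1$. On $X'$ the section $q$ is a homomorphism from $L^{-d_0}$ to $(f')^*\mathcal O(-1)$. Its dual is a homomorphism $(f')^*\mathcal O(1)\to L^{d_0}$ of bounded norm $|q|$. Through it, $(f')^*\eta$ becomes a holomorphic section $w$ of $(T^*X)^{\otimes m}\otimes L^{d_0\ell}$ on $X'$, and $w$ extends to $X$ by the Riemann extension theorem. We have $w\not\equiv0$ because $f'$ is generically a submersion, and $|w|^2\leq C(u')^m$ because $M$ is compact. Lemma \ref{key} then gives $m\leq\lambda d_0\ell$.

Hence the vanishing in Theorem \ref{CDP} holds for $A=\mathcal O_M(1)$ and $C_A=\lambda d_0+1$, and $M$ is rationally connected. This finishes the proof of Theorem \ref{RC}.
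\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{corpoly}.}]
Let $f=[1:f_1:\cdots:f_N]$ and $\phi=\log(1+\sum_i|f_i|^2)$. Then $\Delta\phi=u$ and $0\leq\phi\leq C\log(2+\operatorname{dist}(o,\cdot))$. By \eqref{eq:gauss} and the volume comparison, $E_t\phi\leq C\log t$ for $t\geq2$. Lemma \ref{jensen} with $a=u$ and $b=0$ shows that $f$ has logarithmic growth. Since $\C(f_1,\ldots,f_N)$ is the function field of the Zariski closure of $f(X)$, the corollary follows from Theorem \ref{RC}.
\end{proof}

\section{Hermitian targets and proof of Theorem \ref{main}}

We first record a well-known consequence of negative curvature. A compact Hermitian manifold with $H^h<0$ contains no rational curve. For instance, one may apply Proposition \ref{mean} with $X=\CP^1$, $k=0$ and $\zeta=1$.

\begin{proof}[{\bf Proof of Theorem \ref{main}.}]
Suppose that $f$ is not constant. Embed $Y$ in some $\CP^N$. By compactness, $H^h\leq-\kappa$ for some $\kappa>0$, and $u=\tr_gf^*\omega_{FS}\leq C|df|^2$.

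Apply Proposition \ref{mean} with $k=0$ and with $\zeta$ equal to $1$ on $B_R$, equal to $0$ outside $B_{2R}$, and satisfying $|\partial\zeta|\leq C/R$. By the Cauchy--Schwarz inequality and the volume comparison,
$$\int_{B_R}u\ \leq\ C\,V_o(R)\,R^{-2},\qquad\forall\ R>0.$$
We decompose $X$ into the ball $B_{\sqrt t}$ and the annuli $B_{2^i\sqrt t}\setminus B_{2^{i-1}\sqrt t}$, where $i\geq1$. The upper bound in \eqref{eq:gauss} then gives
$$E_tu\ \leq\ \frac Ct\Big(1+\sum_{i\geq1}2^{2ni}e^{-4^{i-1}/C}\Big)\ \leq\ \frac Ct.$$
Thus $f:X\to\CP^N$ has logarithmic growth.

The Zariski closure $Z$ of $f(X)$ has positive dimension and lies in $Y$. Let $M\to Z$ be a projective resolution. By Theorem \ref{RC}, there is a rational curve in $M$ through two general points. Their images in $Z$ are distinct, so this curve is mapped onto a rational curve in $Y$, which is impossible. Hence $f$ is constant.
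\end{proof}

\begin{remark}
The same proof gives some information about noncompact targets. Let $(Y,h)$ be any Hermitian manifold with $H^h\leq-\kappa<0$, and let $\pi:Y\to\CP^N$ be a holomorphic map with bounded differential. For $X$ as in Theorem \ref{main} and any holomorphic $f:X\to Y$, the map $\pi\circ f$ has logarithmic growth. So it is either constant or dominant onto a rationally connected variety.
\end{remark}

It remains to treat compact K\"ahler targets. The argument follows the scheme of \cite{WY,TY,DT}, with Proposition \ref{mean} in the place of \eqref{eq:Royden}. It uses two further results. By Cao and H\"oring \cite{CH} together with Ou \cite{Ou}, a compact K\"ahler manifold without rational curves has nef canonical bundle. By Demailly and P\u aun \cite{DP}, a nef line bundle with positive top self-intersection on a compact K\"ahler manifold is big.

\begin{proof}[{\bf Proof of Corollary \ref{corKahler}.}]
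Let $m=\dim Y\geq1$ and let $\omega_0$ be a K\"ahler form on $Y$. Since $Y$ has no rational curve, $K_Y$ is nef. By the Aubin--Yau theorem, for each $0<t\leq1$ there is a K\"ahler form
$$\omega_t=t\omega_0-\Ric(\omega_0)+\sqrt{-1}\,\partial\overline\partial\varphi_t\qquad\text{with}\qquad\omega_t^m=e^{\varphi_t}\omega_0^m.$$
It satisfies $\Ric(\omega_t)=-\omega_t+t\omega_0\geq-\omega_t$.

Apply Proposition \ref{mean} with $k=1$ and $\zeta=1$ to the identity map from $(Y,\omega_t)$ to $(Y,h)$. We see that the minimum of $\tr_{\omega_t}\omega_0$ is bounded independently of $t$. On the other hand, $\tr_{\omega_t}\omega_0\geq me^{-\varphi_t/m}$. Hence $\sup\varphi_t\geq-C$. The $\omega_0$-Laplacian of $\varphi_t$ is uniformly bounded below, so Green's formula bounds the mean of $\varphi_t$ from below as well. By the convexity of the exponential,
$$\int_Y\omega_t^m=\int_Ye^{\varphi_t}\omega_0^m\geq C^{-1}.$$
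Letting $t\to0$, we obtain $c_1(K_Y)^m>0$, so $K_Y$ is big. Thus $Y$ is both Moishezon and K\"ahler, hence projective by Moishezon's theorem, and Theorem \ref{main} applies.
\end{proof}

\end{document}
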